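\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{defconst}[lemma]{Definition/Construction}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\op}{^{\mathrm{op}}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
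\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\pr}{pr}

\title{A counterexample to the noncommutative Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14A22, 14G15, 16E35, 19E08}

\keywords{Smooth and proper dg categories, Tate conjecture, Parshin conjecture, twisted tensor products}

\begin{document}

\begin{abstract}
Thomason expressed the Tate conjecture over a finite field in terms of algebraic $K$-theory, and Tabuada conjectured that the resulting statement is true for all smooth and proper dg categories. Over every finite field we construct a smooth and proper dg category for which it is false, at every prime different from the characteristic. The same category disproves the noncommutative Parshin conjecture. It is glued from two pieces, one coming from a nodal cubic, and one from a twisted tensor product of an abelian variety with a gentle algebra.
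\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a finite field $k$, and let $\ell$ be a prime invertible in $k$. By a theorem of Thomason \cite{Th}, the Tate conjecture for $X$, over all finite extensions $k'$ of $k$, amounts to the equalities
\[ \Hom\bigl(\ZZ/\ell^{\infty},\, \pi_{-1} L_{KU} K(X \otimes_k k')\bigr) = 0, \]
where $L_{KU}$ is Bousfield localization at complex $K$-theory. Parshin's conjecture predicts that
\[ K_n(X) \otimes \QQ = 0 \quad \text{for all } n \geq 1. \]
Both statements involve $X$ only through its dg category of perfect complexes. The \emph{noncommutative Tate conjecture} and the \emph{noncommutative Parshin conjecture} of Tabuada assert that they remain true for every smooth and proper dg category over $k$ (see \cite{TabHPD}, \cite{TabSurvey}). These conjectures are compatible with semiorthogonal decompositions, and have been used in this way to prove new cases of the classical ones. In particular, for an admissible subcategory of the derived category of a smooth projective variety they follow from the classical conjectures.

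Here we show that both noncommutative conjectures are false. We construct a smooth and proper dg category $\cZ$ such that the suspension $\Sigma K(k)$ is a retract of $K(\cZ)$, up to multiplication by a nonzero integer.

The construction has two steps. In Theorem~\ref{theorem.gluing} we start from a smooth and proper category which contains a graded affine line with coefficients in a category $\cA$. We remove the origin of this line, glue in the derived category of a nodal cubic, and prove that the outcome is again smooth and proper. In Theorem~\ref{theorem.chart} we find such affine lines inside twisted tensor products of $\cA$ with finite dimensional algebras graded by a group. The coordinate of the line must have cohomological degree $2$. For the algebras we use, this happens when a suitable shift functor of $\cA$ is a product of commutators of autoequivalences.

The last section supplies such a relation for a power of an elliptic curve (Lemma~\ref{lemma.commutators}), and concludes with the counterexample (Theorem~\ref{theorem.main}). The classical conjectures are not affected. Neither do we make any claim about the $p$-adic variant of the noncommutative Tate conjecture in \cite{TabSurvey}.

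Our proofs are algebraic, but several ingredients come from the theory of Fukaya categories of surfaces. The algebras of Section~\ref{section.example} are gentle algebras attached to surfaces with one boundary component (see \cite{HKK}, \cite{LP}). Categories of closed surfaces were glued from pieces along cylinders by Lee \cite{Lee} and by Pascaleff and Sibilla \cite{PS}. For genus at least two those categories are not $\ZZ$-graded. One may think of $\cZ$ as a version with twisted coefficients, in which the twist cancels the obstruction to a $\ZZ$-grading. For earlier counterexamples to conjectures on dg categories which are only smooth or only proper, see Efimov \cite{Ef}.

\section{Notation}

We work over a fixed finite field $k$ of characteristic $p$. By a \emph{category} we mean a small, pretriangulated and idempotent complete dg category over $k$, or equivalently a small idempotent complete $k$-linear stable $\infty$-category. Functors, tensor products, limits and colimits are taken in the derived sense. Gradings of complexes are cohomological, and a complex is called bounded (above, below) or degreewise finite dimensional if its cohomology is.

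For a category $\cX$ we write $\cX(x,y)$ for the complex of morphisms, and $\Ind \cX$ for the ind-completion, that is, the derived category of $\cX$-modules. A functor $q\colon \cX \to \cX'$ extends to $q^*\colon \Ind \cX \to \Ind \cX'$, and the right adjoint $q_*$ of $q^*$ preserves colimits.

\begin{definition}
The functor $q$ is a \emph{homological epimorphism} if $q_*$ is fully faithful. It is a \emph{quotient functor} if it identifies $\cX'$ with the idempotent completion of $\cX / \Ker q$.
\end{definition}

By the Neeman--Thomason localization theorem \cite{Ne}, the quotient functors are those homological epimorphisms for which $\Ker q^*$ is generated by objects of $\cX$. For a quotient functor, every object of the form $x' \oplus x'[1]$ lies in the essential image. Both classes of functors are preserved by passing to opposite categories and by tensoring with a category.

\begin{definition}
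Colimit preserving functors $\Ind \cX \to \Ind \cY$ are the same as objects of $\Ind(\cX\op \otimes \cY)$. Such a functor is \emph{perfect} if this object is compact, that is, if it belongs to the thick subcategory generated by the functors $\cX(x,-) \otimes y$. The category $\cX$ is \emph{smooth} if the identity of $\Ind \cX$ is perfect, and \emph{proper} if all the complexes $\cX(x,y)$ have finite dimensional total cohomology.
\end{definition}

Two standard facts will be used repeatedly.

\begin{remarks} \label{remarks.basic}
(i) Let $g\colon \cX \to \cX'$ and $f\colon \cY \to \cY'$ be functors. Then $(g\op \otimes f)^*$ takes a functor $\Phi$ to $f^* \Phi g_*$. Thus $f^* \Phi g_*$ is perfect whenever $\Phi$ is. In particular, the target of a homological epimorphism with smooth source is smooth.

(ii) We write $K$ for nonconnective algebraic $K$-theory, which takes values in $K(k)$-modules. A quotient functor $q\colon \cX \to \cX'$ gives a fibre sequence $K(\Ker q) \to K(\cX) \to K(\cX')$, see \cite{Sch}. Its boundary map is denoted by $\partial$.
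\end{remarks}

\section{Gluing of categories}

In this section $\cA$ is a smooth and proper category, and $k[z]$ is the polynomial algebra on a generator of degree $2$. We put
\[ \cA[z] = \cA \otimes \Perf k[z], \qquad \cA[z^{\pm 1}] = \cA \otimes \Perf k[z^{\pm 1}]. \]
The localization $l\colon \cA[z] \to \cA[z^{\pm 1}]$ is a quotient functor, and its kernel is generated by the objects $a \otimes k$ with $a \in \cA$. We begin with a criterion for a pullback to be smooth.

\begin{lemma} \label{lemma.pullback}
Let $q_1\colon \cK_1 \to \cT$ be a homological epimorphism, let $q_2\colon \cK_2 \to \cT$ be a quotient functor, and put $\cZ = \cK_1 \times_{\cT} \cK_2$.
\begin{enumerate}
\item The spectrum $K(\cZ)$ is the pullback of $K(\cK_1) \to K(\cT) \leftarrow K(\cK_2)$.
\item If $\cK_1$ and $\cK_2$ are smooth, and $q_{2*} q_1^*$ and $q_{1*} q_2^*$ are perfect, then $\cZ$ is smooth.
\end{enumerate}
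\end{lemma}

\begin{proof}
Let $\cN = \Ker q_2$, and let $\mathcal{P} = \Ind \cK_1 \times_{\Ind \cT} \Ind \cK_2$. The projections $j_1^*$ and $j_2^*$ of $\mathcal{P}$ have the fully faithful right adjoints
\[ j_{1*} N = (N,\, q_{2*} q_1^* N), \qquad j_{2*} N = (q_{1*} q_2^* N,\, N). \]
Colimits in $\mathcal{P}$ are formed componentwise and morphism complexes are pullbacks, so the objects of $\cZ$ are compact in $\mathcal{P}$. They also generate. Indeed, suppose that $(N_1, N_2)$ is right orthogonal to $\cZ$. Testing against the objects $(0,n)$ with $n \in \cN$ shows that $N_2 \cong q_{2*} q_2^* N_2$, so our object is $j_{1*} N_1$. For every $x \in \cK_1$ the object $x \oplus x[1]$ is the first component of an object of $\cZ$, since $q_2$ is a quotient functor. Hence $N_1 = 0$. This proves that $\mathcal{P} = \Ind \cZ$.

The kernel of $j_1^*$ is $\Ker q_2^* = \Ind \cN$. Therefore $j_1\colon \cZ \to \cK_1$ is a quotient functor with the same kernel as $q_2$, and (1) follows.

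The above applies to $\cZ\op$ as well. Tensoring with a compactly generated category preserves limits, since such a category is dualizable. Thus $\Ind(\cZ\op \otimes \cZ)$ is a finite limit, along colimit preserving functors, of the nine categories $\Ind(\cX\op \otimes \cX')$ with $\cX, \cX' \in \{\cK_1, \cT, \cK_2\}$. An object is compact as soon as its nine images are, and the five images involving $\cT$ are induced from the other four. For the identity functor these four are the functors $j_b^* j_{a*}$, namely two identity functors, $q_{2*} q_1^*$ and $q_{1*} q_2^*$. This gives (2).
\end{proof}

Let $Y$ be the nodal cubic obtained from $\mathbb{P}^1_k$ by identifying $0$ with $\infty$, and let $\cY = D^b(\coh Y)$. The next lemma collects what we need to know about this category.

\begin{lemma} \label{lemma.node}
The category $\cY$ is smooth, and there is a quotient functor $\sigma\colon \cY \to \Perf k[z^{\pm 1}]$ with kernel $\Perf Y$, which has the following properties.
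\begin{enumerate}
\item The morphism complexes of $\cY$ are degreewise finite dimensional and bounded below, and on each of them $\sigma$ induces an isomorphism in cohomology in all sufficiently large degrees.
\item There is a functor $\pi\colon \Perf k[z] \to \cY$ with $\sigma_* \cong \pi^* l_*$.
\end{enumerate}
The same holds for $\cY\op$ and $\sigma\op$.
\end{lemma}

\begin{proof}
The bounded derived category of a separated scheme of finite type over a perfect field is smooth by \cite[Theorem~6.3]{Lu}. By \cite{Or2}, the idempotent completion of $\cY / \Perf Y$ depends only on the completion $k[[u,v]]/(uv)$ at the node. It is therefore generated by the object $e$ given by one branch, the other branch gives $e[1]$, and the cohomology of the endomorphism algebra of $e$ is $k[z^{\pm 1}]$. A cocycle representing $z$ defines a map from the free algebra $k[z]$, which becomes a quasi-isomorphism on inverting $z$. This gives $\sigma$. Since $Y$ is projective and Gorenstein, (1) is the usual comparison of $\Ext$ with stable $\Ext$, see \cite[Section~1]{Or1}.

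Let $P$ be the direct image of $\cO_{\mathbb{P}^1}$ on $Y$, so that $\sigma P = e \oplus e[1]$. The sheaf $P$ is maximal Cohen--Macaulay, and locally free away from the node. Hence $\Ext^2_Y(P,P)$ equals the corresponding stable $\Ext$-group at the node, and there is an element $\varphi \in \Ext^2_Y(P,P)$ with $\sigma \varphi = z \oplus 0$. Define $\pi$ by sending $k[z]$ to $P$ and $z$ to $\varphi$. As $k[z]$ is a free algebra, the projection $\sigma P \to e$ gives a map $P \to \sigma_* e$ of objects with a $k[z]$-action. It extends to a map $P[\varphi^{-1}] \to \sigma_* e$. For $y \in \cY$, part (1) yields
\[ \Hom(y, P[\varphi^{-1}]) = \varinjlim_n \Hom(y, P[2n]) = \Hom(\sigma y, e), \]
so the latter map is an isomorphism. This means that $\pi^* l_* l^* \cong \sigma_* l^*$, and (2) follows. For the opposite category we argue in the same way with the inclusion $e \to \sigma P$.
\end{proof}

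The second piece to be glued comes from the following structure.

\begin{definition}
Let $\cX$ be a smooth and proper category. A \emph{chart} on $\cX$ consists of a thick subcategory $\cS$ and a functor $G\colon \cX \to \cA[z]$, such that $G(\cS)$ generates $\Ker l$, and such that
\[ \cX(x,y) \longrightarrow \cA[z](Gx, Gy) \]
is a quasi-isomorphism whenever $x$ or $y$ lies in $\cS$.
\end{definition}

Given a chart, the functor $G$ identifies $\cS$ with $\Ker l$. We write $r\colon \cX \to \cK$ for the quotient functor with kernel $\cS$, and $q\colon \cK \to \cA[z^{\pm 1}]$ for the functor with $qr = lG$. The category $\cK$ behaves like $\cY$, except that its morphism complexes are bounded on the other side.

\begin{lemma} \label{lemma.chart}
For every chart the following hold.
\begin{enumerate}
\item The functor $q$ is a homological epimorphism.
\item The functor $l_* q^*\colon \Ind \cK \to \Ind \cA[z]$ is perfect.
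\item The morphism complexes of $\cK$ are degreewise finite dimensional and bounded above, and on each of them $q$ induces an isomorphism in cohomology in all sufficiently negative degrees.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\cA$ is proper, the cohomology of a morphism complex of $\cA[z]$ is a finitely generated graded $k[z]$-module. In particular it is degreewise finite dimensional and bounded below, and it agrees with its localization at $z$ in large degrees.

(1) Let $C$ be the cone of the counit $G^* G_* \to 1$. For $s \in \cS$ the unit $s \to G_* G s$ is invertible, so $C$ vanishes on $\Ker l$. Let $N, N' \in \cA[z]$. The cone of $z\colon N \to N[2]$ lies in $\Ker l$, and therefore $C(N) \cong C(N)[2]$. On the other hand $\cX$ is smooth, so $G^* G_*$ lies in the thick subcategory generated by the functors $\cA[z](Gx,-) \otimes Gy$. It follows that the complex of morphisms from $N'$ to $C(N)$ is bounded below. Being periodic, it is acyclic. Thus $C = 0$, and $G_*$ is fully faithful. Now $r_* q_* = G_* l_*$ and $r_*$ are fully faithful, and hence so is $q_*$.

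(2) For $s \in \cS$ and $M \in \Ind \cX$ we have $\Hom(Gs, G^*M) = \Hom(s, M)$. Consequently $G^* r_*$ takes values in the right orthogonal of $\Ker l$, and
\[ G^* r_* \cong l_* l^* G^* r_* \cong l_* q^* r^* r_* \cong l_* q^*. \]
The left hand side is perfect by Remarks~\ref{remarks.basic}.

(3) Let $x, y \in \cX$. The fibre $y'$ of $y \to r_* r y$ lies in $\Ind \cS$. By the proof of (2), the object $G^* y'$ is the fibre of $Gy \to l_* l G y$. Moreover $G^*$ is a quasi-isomorphism on morphisms from $x$ to $y'$. Hence the square
\[ \begin{array}{ccc}
\cX(x,y) & \longrightarrow & \cA[z](Gx,Gy) \\
\downarrow & & \downarrow \\
\cK(rx,ry) & \longrightarrow & \cA[z^{\pm 1}](lGx,lGy)
\end{array} \]
is cartesian. The upper left corner has finite dimensional cohomology. The cone of the right hand map is degreewise finite dimensional and bounded above, while the cone of the upper map is bounded below. This proves (3) for $rx$ and $ry$, and the statement passes to direct summands.
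\end{proof}

We can now glue the two pieces. The two bounds complement each other, and the result is proper.

\begin{theorem} \label{theorem.gluing}
For every chart, the pullback
\[ \cZ = \cK \times_{\cA[z^{\pm 1}]} (\cA \otimes \cY) \]
of $q$ and $1 \otimes \sigma$ is smooth and proper.
\end{theorem}

\begin{proof}
A morphism complex of $\cZ$ is the fibre of a map $H_1 \oplus H_2 \to H$, where $H_1$, $H_2$ and $H$ are morphism complexes of $\cK$, $\cA \otimes \cY$ and $\cA[z^{\pm 1}]$. All three are degreewise finite dimensional. Since $\cA$ is proper, Lemma~\ref{lemma.node}(1) carries over to $1 \otimes \sigma$. In large degrees $H_1$ has no cohomology and $H_2 \to H$ is an isomorphism in cohomology. In very negative degrees the same is true with $H_1$ and $H_2$ interchanged. Thus $\cZ$ is proper.

The categories $\cK$ and $\cA \otimes \cY$ are smooth, and $q$ is a homological epimorphism, so we may use Lemma~\ref{lemma.pullback}. By Lemma~\ref{lemma.node}(2) we have
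\[ (1 \otimes \sigma)_* q^* \cong (1 \otimes \pi)^* l_* q^*, \]
which is perfect by Lemma~\ref{lemma.chart}(2). The opposite of a chart is a chart with coefficients in $\cA\op$. The same computation for the opposite categories shows that the bimodule corresponding to $q_* (1 \otimes \sigma)^*$ is compact. Hence $\cZ$ is smooth.
\end{proof}

The last result of this section explains how a relation in $K_0(\cX)$ shows up in the $K$-theory of $\cZ$. We denote Euler forms by $\chi$.

\begin{proposition} \label{proposition.retract}
In the situation of Theorem~\ref{theorem.gluing}, assume that $K_1(\cA)$ is a torsion group. Let $v \in K_0(\cA)$ be a class such that $\chi(a,v) \neq 0$ for some $a \in \cA$, and such that $v \otimes [k] \in K_0(\Ker l) = K_0(\cS)$ maps to zero in $K_0(\cX)$. Then there are maps
\[ \Sigma K(k) \longrightarrow K(\cZ) \longrightarrow \Sigma K(k) \]
whose composite is multiplication by a nonzero integer.
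\end{proposition}

\begin{proof}
In characteristic $p$ the functor $K(-)[1/p]$ on dg categories is $\mathbb{A}^1$-homotopy invariant, by \cite{TabA1}. The homotopy $k[z] \to k[z][t]$ given by $z \mapsto tz$ therefore shows that $K_1(\cA[z])[1/p] = K_1(\cA)[1/p]$. Thus $K_1(\cA[z])$ is a torsion group.

The class $[k]$ vanishes in $K_0(k[z])$, because $z$ has even degree. Choose $\eta \in K_1(k[z^{\pm 1}])$ with $\partial \eta = [k]$. The obstruction to lifting $\eta$ along $\sigma$ lies in the kernel of $K_0(\Perf Y) \to K_0(\cY)$. Now $K_0(\Perf Y) = \ZZ \oplus \Pic Y$, and rank and Euler characteristic are defined on $K_0(\cY)$. So this kernel is contained in the finite group $\Pic^0 Y = k^{\times}$, and a nonzero multiple of $\eta$ lifts to $K_1(\cY)$.

By assumption there is a class $\xi_1 \in K_1(\cK)$ with $\partial \xi_1 = v \otimes [k]$. The difference $q \xi_1 - v \otimes \eta$ has boundary zero in $K_0(\Ker l)$. It thus comes from $K_1(\cA[z])$, and has finite order. By Lemma~\ref{lemma.pullback}(1) there are an integer $n \neq 0$ and a class $\xi \in K_1(\cZ)$ which maps to $n \xi_1$.

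The class $\xi$ defines a map $\Sigma K(k) \to K(\cZ)$ of $K(k)$-modules. In the other direction we take
\[ K(\cZ) \longrightarrow K(\cK) \xrightarrow{\ \partial\ } \Sigma K(\Ker l) \longrightarrow \Sigma K(k), \]
where the last map is induced by the functor $\cA[z](a \otimes k[z], -)$. This functor sends $b \otimes k$ to $\cA(a,b)$, so it maps $\Ker l$ to $\Perf k$. The composite is the $K(k)$-linear map given by $n \chi(a,v) \in K_0(k) = \ZZ$.
\end{proof}

\section{Twisted tensor products}

As before, $\cA$ is a smooth and proper category. In addition we fix a free group $F$ acting on $\cA$. To give such an action is to choose one autoequivalence for each generator.

\begin{defconst}
Let $\cC$ be another category with an action of $F$. The \emph{twisted tensor product} $\cA \otimes^F \cC$ is the category of homotopy orbits for the diagonal action on $\cA \otimes \cC$. It is generated by objects $a \otimes M$, with $a \in \cA$ and $M \in \cC$. There are natural isomorphisms $ga \otimes gM \cong a \otimes M$ for $g \in F$, and the morphisms are given by
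\begin{equation} \label{equation.hom}
(\cA \otimes^F \cC)(a \otimes M,\, b \otimes N) = \bigoplus_{g \in F} \cA(a, gb) \otimes_k \cC(M, gN).
\end{equation}
The construction is functorial for equivariant functors and equivariant natural transformations.
\end{defconst}

Now let $\Lambda$ be a finite dimensional $F$-graded algebra of finite global dimension. We assume that $\Rad \Lambda$ is a graded ideal, with a complement spanned by orthogonal idempotents of trivial degree. The group acts on graded right modules by $(gM)_{gh} = M_h$. For the rest of the section we put
\[ \cC = D^b(\gr \Lambda), \qquad \cX = \cA \otimes^F \cC, \]
where $\gr \Lambda$ is the category of finite dimensional graded modules. The derived Nakayama functor $\nu$ is a Serre functor on $\cC$, and commutes with the action of $F$. For algebras twisted by a bicharacter, formula \eqref{equation.hom} corresponds to the description of $\Ext$ in \cite[Theorem~3.7]{BO}.

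We first check that twisting preserves the two finiteness conditions.

\begin{lemma}
The category $\cX$ is smooth and proper.
\end{lemma}

\begin{proof}
The cohomology of $\bigoplus_g \cC(M, gN)$ is the ungraded $\Ext^*_{\Lambda}(M,N)$, which is finite dimensional. So $\cX$ is proper by \eqref{equation.hom}.

The minimal graded projective resolution of the bimodule $\Lambda$ is finite. Its terms are finite sums of bimodules $\Lambda f \otimes gk \otimes f' \Lambda$, with idempotents $f$ and $f'$. Tensoring with this resolution, we see that the identity of $\Ind \cX$ lies in the thick subcategory generated by the functors induced by
\[ M \longmapsto Mf \otimes gk \otimes f' \Lambda. \]
Such a functor is the right adjoint of $- \otimes f\Lambda\colon D^b(\gr k) \to \cC$, followed by $- \otimes gk \otimes f' \Lambda$. Since $\cA \otimes^F D^b(\gr k) = \cA$, the induced functor has the form $\beta^* \alpha_*$ for two functors $\alpha, \beta\colon \cA \to \cX$. It is perfect by Remarks~\ref{remarks.basic}, because $\cA$ is smooth.
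\end{proof}

The main result of this section turns a spherical graded module into a chart. The degree of the coordinate on the chart depends on the twist.

\begin{theorem} \label{theorem.chart}
Let $U$ be a graded $\Lambda$-module with $\dim_k \Ext^*_{\Lambda}(U,U) = 2$. Assume that $\nu U \cong wU[d]$ for an integer $d$ and an element $w \neq 1$ of $F$, and that $w$ acts on $\cA$ by a functor isomorphic to $[d+1]$. Then $\cX$ has a chart in which $\cS$ is generated by the objects $a \otimes U$, and $G(a \otimes U) \cong (a \otimes k)[1]$.
\end{theorem}

\begin{proof}
Let $\cU$ be the full dg subcategory of $\cC$ on the objects $gU$ with $g \in F$. By the assumptions and Serre duality, the cohomology of $\cU(gU, hU)$ is $k$ for $h = g$, is $k[-d]$ for $h = gw$, and is zero otherwise. Since $w$ has infinite order, there is no room for higher products. Up to shifting its objects, $\cU$ is thus a disjoint union of doubly infinite linear quivers with radical square zero.

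Let $\cD$ be the category of right $\cU$-modules with finite dimensional total cohomology. It is generated by the simple modules $k_g$ at the objects $gU$. From their minimal resolutions we read off that $\cD(k_{gw^n}, k_g)$ has one dimensional cohomology for $n \geq 0$, spanned by a composite of $n$ of the basic extensions
\[ \zeta\colon k_{hw} \longrightarrow k_h[1-d], \]
and that there are no other morphisms between shifts of the simple modules.

Consider the equivariant functor $G_0\colon \cC \to \cD$ which restricts $\cC(-,M)$ to $\cU$. The module $G_0(wU)$ is the fibre of $\zeta\colon k_w \to k_1[1-d]$. By Yoneda's lemma, $G_0$ is a quasi-isomorphism on $\cC(gU, M)$ for all $M$. For $U' \in \cU$, Serre duality identifies $G_0(\nu U')$ with the $k$-dual of $\cU(U',-)$. Hence
\[ \cD(G_0 M, G_0 \nu U') \cong (G_0 M)(U')^* = \cC(U', M)^* \cong \cC(M, \nu U'), \]
and this identification is inverse to the map induced by $G_0$. Every $gU$ is a shift of an object $\nu U'$, so $G_0$ is a quasi-isomorphism on $\cC(M, gU)$ as well. By \eqref{equation.hom}, the induced functor $G\colon \cX \to \cA \otimes^F \cD$ is a quasi-isomorphism on $\cX(x,y)$ whenever $x$ or $y$ lies in $\cS$.

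It remains to identify $\cA \otimes^F \cD$ with $\cA[z]$. The functor $a \mapsto a \otimes k_1$ has the natural endomorphism
\[ z\colon\ a \otimes k_1 \cong wa \otimes k_w \xrightarrow{1 \otimes \zeta} wa \otimes k_1[1-d] \cong a \otimes k_1[2]. \]
As $k[z]$ is a free algebra, this defines a functor $\cA[z] \to \cA \otimes^F \cD$. Its image generates, since $a \otimes k_g \cong g^{-1}a \otimes k_1$. By \eqref{equation.hom}, the morphisms from $a \otimes k_1$ to $b \otimes k_1$ are
\[ \bigoplus_{n \geq 0} \cA(a, w^{-n} b) \otimes_k \cD(k_1, k_{w^{-n}}), \]
and composition with $z^n$ maps the zeroth summand quasi-isomorphically onto the $n$th. The functor is therefore an equivalence. Finally, $G(a \otimes U) \cong G(wa \otimes wU)$ is the fibre of $z$, which corresponds to $(a \otimes k)[1]$.
\end{proof}

\section{The counterexample} \label{section.example}

It remains to find an algebra $\Lambda$ and a category $\cA$ to which the previous sections apply. Fix an integer $n \geq 1$, to be specified below, and put $m = 4n$. Let $F$ be free on $x_0, y_0, \dots, x_{n-1}, y_{n-1}$, and let
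\[ w = \prod_{t=0}^{n-1} x_t y_t x_t^{-1} y_t^{-1}. \]

\begin{defconst}
Let $i \mapsto i'$ be the involution of $\{1, \dots, m\}$ which interchanges $4t+1$ with $4t+3$, and $4t+2$ with $4t+4$. Let $H$ be the algebra of upper triangular $m \times m$ matrices, with matrix units $e_{ij}$. We define $\Lambda$ to be the subalgebra spanned by the idempotents $f_i = e_{ii} + e_{i'i'}$ and the elements $e_{ij}$ with $i < j$. Put
\[ h_{4t+1} = x_t, \qquad h_{4t+2} = h_{4t+3} = 1, \qquad h_{4t+4} = y_t, \]
and grade $\Lambda$ by giving $e_{ij}$ the degree $h_i^{-1} h_j$. Let $P_i = P_{i'} = f_i \Lambda$. Let $R_i$ be the $\Lambda$-module $e_{ii} H$, graded by giving $e_{ij}$ the degree $h_j$, and let $R_{m+1} = 0$. We set $U = R_1$.
\end{defconst}

The homological properties of this algebra can be computed by hand.

\begin{lemma} \label{lemma.gentle}
The algebra $\Lambda$ has finite global dimension. Moreover, $\Ext^*_{\Lambda}(U,U)$ is two dimensional and $\nu U \cong wU[m-1]$. If $F$ acts on $\cA$, and every $x_t$ and $y_t$ sends $v \in K_0(\cA)$ to $-v$, then $v \otimes [U] = 0$ in $K_0(\cX)$.
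\end{lemma}

\begin{proof}
Left multiplication by $e_{ii}$ maps $P_i$ onto $R_i$, and the kernel is spanned by the $e_{i'j}$ with $j > i'$. Taking degrees into account, we get exact sequences
\[ 0 \longrightarrow h_i h_{i'}^{-1} R_{i'+1} \longrightarrow h_i P_i \longrightarrow R_i \longrightarrow 0. \]
Put $i_0 = 1$ and $i_{s+1} = i_s' + 1$. This is the sequence $1, 4, 3, 2, 5, 8, 7, 6, \dots$, which passes through every index and reaches $i_m = m+1$. Hence all the $R_i$ have finite projective dimension. Since $\Rad P_i \cong R_{i+1} \oplus R_{i'+1}$ as ungraded modules, the global dimension is finite.

Splicing the sequences gives a projective resolution of $U$ with terms
\[ c_s h_{i_s} P_{i_s} \quad (0 \leq s \leq m-1), \qquad \text{where } c_0 = 1 \text{ and } c_{s+1} = c_s h_{i_s} h_{i_s'}^{-1}. \]
The differential from position $s+1$ to position $s$ is left multiplication by $e_{i_s', i_{s+1}}$. The successive factors $h_{i_s} h_{i_s'}^{-1}$ are $x_0, y_0, x_0^{-1}, y_0^{-1}, x_1, \dots$, so that $c_m = w$.

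Apply $\Hom_{\Lambda}(-,U)$. The term in position $s$ has the basis $e_{1,i_s}$, $e_{1,i_s'}$. For $s < m-1$ the differential kills the first vector and sends the second to $e_{1,i_{s+1}}$. The cohomology is thus spanned by $e_{11}$ in position $0$ and $e_{1m}$ in position $m-1$. The latter cocycle sends a generator of degree $c_{m-1} h_{i_{m-1}} = w h_m$ to an element of degree $h_m$, so it is a morphism $U \to wU[m-1]$ in $\cC$.

Next apply $\Hom_{\Lambda}(-,\Lambda)$. For $s < m-1$ the differential on $\Lambda f_{i_s}$ is right multiplication by $e_{i_s', i_{s+1}}$. Its kernel is spanned by the $e_{j,i_s}$ with $j < i_s$, and its image by the $e_{j,i_{s+1}}$ with $j < i_{s+1}$. Since $i_0 = 1$, the only cohomology is $H e_{mm}$, in position $m-1$. The dual of $H e_{mm}$ is $U$. As $\End_{\Lambda}(U) = k$, we obtain $\nu U \cong gU[m-1]$ for some $g \in F$. There is a nonzero morphism $U \to \nu U$, so $g = w$.

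Finally, the resolution gives
\[ v \otimes [U] = \sum_{s=0}^{m-1} (-1)^s\, (c_s h_{i_s})^{-1} v \otimes [P_{i_s}] = \sum_{i=1}^m h_i^{-1} v \otimes [P_i], \]
because $c_s$ acts on $v$ by $(-1)^s$. One of $h_i$ and $h_{i'}$ is trivial and the other is a generator, so the terms for $i$ and $i'$ cancel.
\end{proof}

We turn to the category $\cA$. Choose an elliptic curve $E$ over $k$, with origin $o$. Let $A$ be the autoequivalence $- \otimes \cO(o)$ of $\Perf E$, which is the spherical twist in $\cO_o$. Let $B$ be the spherical twist in $\cO_E$, which sends $M$ to the cone of $R\Gamma(M) \otimes \cO_E \to M$. We denote by $\Gamma$ the group of isomorphism classes of autoequivalences of $\Perf(E^2)$ generated by $A \boxtimes 1$, $B \boxtimes 1$ and the automorphisms in $\mathrm{GL}_2(\ZZ)$. The following lemma provides both the required relation and an invariant class.

\begin{lemma} \label{lemma.commutators}
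\begin{enumerate}
\item The shift $[2]$ is a product of commutators in $\Gamma$.
\item There is a class $v_0 \in K_0(E^2 \times E^2) \otimes \QQ$ which is fixed by $\gamma \boxtimes \gamma$ for all $\gamma \in \Gamma$, and for which $\chi(-, v_0)$ is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D_1 = \{o\} \times E$ and $D_2 = E \times \{o\}$, and let $D_3$ and $D_4$ be the diagonal and the antidiagonal of $E^2$.

(1) By \cite[Proposition~2.13]{ST} we have the braid relation $ABA \cong BAB$. The kernel of $B$ is $\cO(-D_3)[1]$, so the kernel of $ABA$ is $\cO(D_1 + D_2 - D_3)[1]$, the shifted Poincar\'e bundle. Mukai's inversion formula \cite[Theorem~2.2]{Mu} gives $(ABA)^2 \cong (-1)^*[1]$, and hence $(ABA)^4 \cong [2]$. These are isomorphisms between kernels whose endomorphisms are scalars, so it suffices to know them over $\bar{k}$.

Put $a = A \boxtimes 1$ and $b = B \boxtimes 1$. Let $a_j$ be the functor $- \otimes \cO(D_j)$. Then $a_1 = a$, and every $a_j$ is conjugate to $a$ by an element of $\mathrm{GL}_2(\ZZ)$. If $x$ is a Weierstrass coordinate on $E$, then the function $x(P) - x(Q)$ on $E^2$ has divisor $D_3 + D_4 - 2D_1 - 2D_2$. Thus $a_3 a_4 = a_1^2 a_2^2$ in $\Gamma$. In the abelianization of $\Gamma$ this relation gives $a^2 = 1$, and the braid relation gives $a = b$. Hence $[2] = (aba)^4$ has trivial image there.

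(2) Let $V \subseteq K_0(E^2) \otimes \QQ$ be spanned by $1$, the classes $d_j = [\cO_{D_j}]$ for $j = 1,2,3$, and the class $\mathrm{pt}$ of the origin. We have $d_j^2 = 0$, and $d_i d_j = \mathrm{pt}$ for $i \neq j$. So $V$ is the subalgebra generated by the line bundles $\cO(D_1)$, $\cO(D_2)$, $\cO(D_3)$ and their inverses. By the theorem of the cube, the pullback of $\cO(o)$ along any map $(P,Q) \mapsto \lambda P + \mu Q$ with $\lambda, \mu \in \ZZ$ is a product of powers of these three. Therefore $V$ is stable under $a$ and $\mathrm{GL}_2(\ZZ)$. The functor $b$ acts by $1 - \pr_2^* \pr_{2*}$, and $\pr_2^* \pr_{2*}$ maps $1, d_1, d_2, d_3, \mathrm{pt}$ to $0, 1, 0, 1, d_2$. Thus $V$ is stable under $\Gamma$.

The Euler form is $\Gamma$-invariant, and it is nondegenerate on $V$. Indeed, $1$ and $\mathrm{pt}$ span a hyperbolic plane orthogonal to the $d_j$, and $\chi(d_i, d_j) = \delta_{ij} - 1$. Let $v_0$ be the image under $\boxtimes$ of the tensor in $V \otimes V$ dual to this form. It is invariant. By the K\"unneth formula the Euler form is nondegenerate on $V \otimes V$, so $\chi(-, v_0) \neq 0$.
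\end{proof}

All the pieces are now in place, and we can prove that the two conjectures fail.

\begin{theorem} \label{theorem.main}
Over every finite field $k$, of characteristic $p$, there is a smooth and proper dg category $\cZ$ with the following properties.
\begin{enumerate}
\item For every prime $\ell \neq p$ we have $\Hom(\ZZ/\ell^{\infty}, \pi_{-1} L_{KU} K(\cZ)) \neq 0$.
\item The group $K_1(\cZ)$ contains an element of infinite order.
\end{enumerate}
Thus $\cZ$ satisfies neither the noncommutative Tate conjecture nor the noncommutative Parshin conjecture.
\end{theorem}

\begin{proof}
By Lemma~\ref{lemma.commutators} we may write $[2] = \prod_{t=0}^{n-1} \alpha_t \beta_t \alpha_t^{-1} \beta_t^{-1}$ in $\Gamma$. We use this value of $n$, and put
\[ \cA = \Perf\bigl((E^2)^{2n}\bigr). \]
Let $x_t$ act on $\cA$ by $\alpha_t^{\boxtimes 2n}[1]$, and $y_t$ by $\beta_t^{\boxtimes 2n}[1]$. The shifts cancel in the commutators, so $w$ acts by $[2]^{\boxtimes 2n} = [m]$. By Lemma~\ref{lemma.gentle}, Theorem~\ref{theorem.chart} applies with $d = m-1$. We obtain a chart on $\cX$, and Theorem~\ref{theorem.gluing} gives a smooth and proper category $\cZ$.

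Next we verify the hypotheses of Proposition~\ref{proposition.retract}. After clearing denominators and torsion, a multiple of $v_0^{\boxtimes n}$ gives a class $v \in K_0(\cA)$ with $\chi(-,v) \neq 0$, which each of the finitely many generators of $F$ sends to $-v$. The image of $v \otimes [k]$ in $K_0(\cX)$ is $-v \otimes [U]$, and this is zero by Lemma~\ref{lemma.gentle}. Moreover, the higher $K$-groups of a product of elliptic curves over a finite field are torsion. This is a theorem of Kahn \cite{Ka}, based on the proof by Spiess \cite{Sp} of the Tate conjecture for these varieties. Hence there are maps
\[ \Sigma K(k) \longrightarrow K(\cZ) \longrightarrow \Sigma K(k) \]
whose composite is multiplication by an integer $N \neq 0$. Since $\pi_1 \Sigma K(k) = \ZZ$, this proves (2).

For (1), recall from \cite{Bo} that $L_{KU} K(k)$ is the pullback of
\[ K(k)_{\QQ} \longrightarrow \Bigl( \prod_{\ell} L_{K(1),\ell} K(k) \Bigr)_{\QQ} \longleftarrow \prod_{\ell} L_{K(1),\ell} K(k), \]
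where $L_{K(1),\ell}$ denotes localization at mod $\ell$ complex $K$-theory. For $\ell \neq p$, Quillen's computation \cite{Qu} identifies $L_{K(1),\ell} K(k)$ with the fibre of $\psi^{|k|} - 1$ on $\ell$-adic complex $K$-theory. Its homotopy group in degree $-1$ is therefore $\ZZ_{\ell}$. Since $K_{-1}(k) = 0$, the Mayer--Vietoris sequence shows that $\pi_{-2} L_{KU} K(k)$ contains $\QQ_{\ell}/\ZZ_{\ell} = \ZZ/\ell^{\infty}$. Our maps induce homomorphisms
\[ \pi_{-2} L_{KU} K(k) \longrightarrow \pi_{-1} L_{KU} K(\cZ) \longrightarrow \pi_{-2} L_{KU} K(k) \]
with composite $N$. Multiplication by $N$ is nonzero on $\ZZ/\ell^{\infty}$, so the first homomorphism is nonzero on this subgroup.
\end{proof}

We conclude by noting that the result does not depend on the version of $K$-theory used, and that it can be phrased as the existence of non-algebraic classes.

\begin{remarks}
(i) The spectrum $\Sigma K(k)$ is connective, so the first of our two maps factors through the connective $K$-theory of $\cZ$. Theorem~\ref{theorem.main} is therefore also true for connective $K$-theory.

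(ii) For $\ell \neq p$ the comparison map
\[ K_0(\cZ) \otimes \QQ_{\ell} \longrightarrow \pi_0 L_{K(1),\ell} K(\cZ) \otimes \QQ \]
is not surjective. Indeed, its target maps onto $\pi_{-1} L_{K(1),\ell} K(k) \otimes \QQ = \QQ_{\ell}$, and on $K_0(\cZ)$ this map factors through $K_{-1}(k) = 0$.
\end{remarks}

\begin{thebibliography}{99}

\bibitem{BO} P.~A. Bergh and S. Oppermann, \emph{Cohomology of twisted tensor products}, J. Algebra \textbf{320} (2008), 3327--3338.

\bibitem{Bo} A.~K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology \textbf{18} (1979), 257--281.

\bibitem{Ef} A.~I. Efimov, \emph{Categorical smooth compactifications and generalized Hodge-to-de Rham degeneration}, Invent. Math. \textbf{222} (2020), 667--694.

\bibitem{HKK} F. Haiden, L. Katzarkov and M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 247--318.

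\bibitem{Ka} B. Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{36} (2003), 977--1002.

\bibitem{Lee} H. Lee, \emph{Homological mirror symmetry for open Riemann surfaces from pair-of-pants decompositions}, preprint, 2016.

\bibitem{LP} Y. Lekili and A. Polishchuk, \emph{Derived equivalences of gentle algebras via Fukaya categories}, Math. Ann. \textbf{376} (2020), 187--225.

\bibitem{Lu} V.~A. Lunts, \emph{Categorical resolution of singularities}, J. Algebra \textbf{323} (2010), 2977--3003.

\bibitem{Mu} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981), 153--175.

\bibitem{Ne} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992), 547--566.

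\bibitem{Or1} D. Orlov, \emph{Triangulated categories of singularities and D-branes in Landau--Ginzburg models}, Proc. Steklov Inst. Math. \textbf{246} (2004), 227--248.

\bibitem{Or2} D. Orlov, \emph{Formal completions and idempotent completions of triangulated categories of singularities}, Adv. Math. \textbf{226} (2011), 206--217.

\bibitem{PS} J. Pascaleff and N. Sibilla, \emph{Fukaya categories of higher-genus surfaces and pants decompositions}, preprint, 2021.

\bibitem{Qu} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. (2) \textbf{96} (1972), 552--586.

\bibitem{Sch} M. Schlichting, \emph{Negative $K$-theory of derived categories}, Math. Z. \textbf{253} (2006), 97--134.

\bibitem{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001), 37--108.

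\bibitem{Sp} M. Spiess, \emph{Proof of the Tate conjecture for products of elliptic curves over finite fields}, Math. Ann. \textbf{314} (1999), 285--290.

\bibitem{TabA1} G. Tabuada, \emph{$\mathbb{A}^1$-homotopy invariance of algebraic $K$-theory with coefficients and du Val singularities}, Ann. K-Theory \textbf{2} (2017), 1--25.

\bibitem{TabHPD} G. Tabuada, \emph{HPD-invariance of the Tate, Beilinson and Parshin conjectures}, preprint, 2017.

\bibitem{TabSurvey} G. Tabuada, \emph{Noncommutative counterparts of celebrated conjectures}, $K$-theory in algebra, analysis and topology, Contemp. Math., vol.~749, Amer. Math. Soc., 2020.

\bibitem{Th} R.~W. Thomason, \emph{A finiteness condition equivalent to the Tate conjecture over $\mathbb{F}_q$}, Algebraic $K$-theory and algebraic number theory, Contemp. Math., vol.~83, Amer. Math. Soc., 1989, pp.~385--392.

\end{thebibliography}

\end{document}
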